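\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Bx}{\mathbf{x}}
\newcommand{\Br}{\mathbf{r}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Power-free values in any number of variables]{Power-free values of polynomials in any number of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F\in\bZ[x_1,\dots,x_n]$ be a square-free polynomial whose irreducible factors have degree at most $d$, and let $k\ge2$. We show that $F$ has the expected density of $k$-free values whenever $k>7d/12$ or $k\ge d-2$. In particular, this settles the square-free problem for quartics in any number of variables. For general $F$ the density was previously known when $k\ge(3d+1)/4$ or $k\ge d-1$. The main new tool is a bound for the number of points in a small box on a plane curve modulo $p^2$.
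\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\bZ[x_1,\dots,x_n]$ be non-constant and \emph{square-free}, meaning that it has no repeated factor over $\bQ$. Let $d$ be the largest degree of an irreducible factor of $F$. It is conjectured that for every $k\ge2$ the proportion of points $\Bx$ in a large cube for which $F(\Bx)$ is $k$-free tends to the product of the local densities. Lapkova and Xiao proved this for $k\ge(3d+1)/4$ in \cite{LX1} and for $k=d-1$ in \cite{LX2}. In this paper we lower the permissible value of $k$ for every $d\ge4$, with no condition on the shape of $F$.

For $n=1$ the problem has a long history. Ricci \cite{Ric} treated $k\ge d$. For $k=d-1$, Erd\H{o}s \cite{Erd} found infinitely many $k$-free values, Hooley \cite{Hoo} gave the asymptotic formula, and Reuss \cite{Reu} saved a power in the error term. Building on work of Heath-Brown \cite{HB1} and Salberger \cite{Sal}, Browning \cite{Bro} reached $k\ge(3d+1)/4$. Heath-Brown \cite{HB2} reached $k\ge(5d+3)/9$ for the binomials $x^d+c$. The case $k=d-2$ was recently completed by OpenAI \cite{OAI}. Granville \cite{Gra} deduced the conjecture in one variable from the $abc$-conjecture, and Poonen \cite{Poo} extended this to all $n$ with a weaker notion of density.

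In several variables, better ranges are known for special $F$, such as binary forms \cite{Gre,Xia} and certain invariant polynomials \cite{Bha}. For inhomogeneous polynomials in two variables, Hooley \cite{Hoo2} considered $k\ge3d/4-1$ and Browning \cite{Bro} considered $k>39d/64$. They obtained lower bounds rather than asymptotic formulae, except when $F$ splits into linear factors over $\Qb$ \cite{Hoo3}.

Write $|\Bx|=\max_i|x_i|$, and put
\[N_{F,k}(B)=\#\{\Bx\in\bZ^n:|\Bx|\le B,\ F(\Bx)\text{ is $k$-free}\}\]
and
\[\rho_F(m)=\#\{\Bx\in(\bZ/m\bZ)^n:F(\Bx)\equiv0\pmod m\}.\]

\begin{theorem}\label{MT}
Let $F\in\bZ[x_1,\dots,x_n]$ be square-free, with irreducible factors of degree at most $d$. Let $k\ge2$, and suppose that $k>7d/12$ or $k\ge d-2$. Then
\[N_{F,k}(B)=C_{F,k}(2B)^n+o_F(B^n),\qquad C_{F,k}=\prod_p\Big(1-\frac{\rho_F(p^k)}{p^{nk}}\Big).\]
The constant $C_{F,k}$ is positive unless some $p^k$ divides every value of $F$.
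\end{theorem}

The second condition adds only the pair $(d,k)=(4,2)$ to the first. In the first range we can also save a power and restrict to prime inputs. Neither was possible with the method of \cite{LX2}.

\begin{theorem}\label{MT2}
Let $F$ and $d$ be as above, and let $k\ge2$ satisfy $k>7d/12$. If $k=3$, suppose that no irreducible quintic factor of $F$ is a polynomial in a single linear form. Then for some $\delta>0$ we have
\[N_{F,k}(B)=C_{F,k}(2B)^n+O_F(B^{n-\delta}).\]
Moreover, for every $A>0$, the number of $n$-tuples of primes up to $B$ at which $F$ is $k$-free is
\begin{equation}\label{primes}
\pi(B)^n\prod_p\Big(1-\frac{\rho_F^*(p^k)}{\varphi(p^k)^n}\Big)+O_{F,A}\Big(\frac{B^n}{(\log B)^A}\Big),
\end{equation}
where $\rho_F^*$ counts the zeros all of whose coordinates are units.
\end{theorem}

The sieve in \cite{LX1,LX2} controls the primes $p$ with $p^2\mid F(\Bx)$ up to about $B$. The next theorem takes us up to $B^{4/3}$. Using subscripts for derivatives in the first two variables, put
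\[H_f=f_{11}f_2^2-2f_{12}f_1f_2+f_{22}f_1^2.\]

\begin{theorem}\label{curve}
Let $f\in\bZ[x,y]$ have degree at most $d$, let $p$ be a prime, and let $p^{3/4}\le B\le p$. Then any square of side $B$ contains $O_d(B^{2/3})$ integer points with $p^2\mid f(x,y)$ and $p\nmid H_f(x,y)$.
\end{theorem}

Modulo $p$ there are typically about $B^2/p$ solutions, which is more than $B^{2/3}$. Thus the proof has to see the second power of $p$.

The paper is organized as follows. In \S\ref{prelim} we set up the simple sieve. In \S\ref{mid} we prove Theorem \ref{curve} by Stepanov's method and apply it to the middle range of primes. The use of an auxiliary polynomial in a point and a direction comes from the recent work on the Szemer\'edi--Trotter theorem in positive characteristic, due to Lewko \cite{Lew}; see also Miao and Xie \cite{MX}. To pass from $p$ to $p^2$ we adjoin a Fermat quotient as a further variable. Related uses of liftings modulo $p^2$ occur in the work of Heath-Brown \cite{HB0}, Buium \cite{Bui} and Langer \cite{Lan}.

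In \S\ref{large} we treat the primes beyond $B^{4/3}$ by the determinant method on the threefold $f(x,y)=aq^k$. This succeeds when $\frac43(1-\frac{4k}{3d})<(\frac23)^3$, which is the condition $k>7d/12$. In \S\ref{quartic} we treat quartics by passing to the complementary divisor, as Hooley does in \cite{Hoo2}. In \S\ref{one} we deal with polynomials in one linear form by extending the method of \cite{HB2}. For these, and only when $(d,k)=(4,2)$ or $(5,3)$, we quote the main theorem of \cite{OAI}. We do not reach the full conjecture; in particular we prove nothing about square-free values when $d\ge5$.

\section{Preliminaries}\label{prelim}

Implied constants may depend on $F$, $k$ and $\ep$. The letter $\delta$ denotes a small positive constant which may change from line to line. We assume that no $p^k$ divides all values of $F$, since otherwise the theorems are trivial.

By \cite[Lemma 2.1]{LX1} we have $\rho_F(p^k)\ll p^{nk-2}$. Hence $C_{F,k}>0$, and
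\begin{equation}\label{rho}
\rho_F(b^k)\ll b^{nk-2+\ep}\qquad\text{for square-free }b.
\end{equation}
We need two more known results. The first is the Ekedahl sieve, in the form of \cite[Theorem 3.3]{Bha}.

\begin{lemma}\label{Eke}
Let $G_1,G_2\in\bZ[x_1,\dots,x_n]$ be coprime over $\bQ$, and let $M\ge2$. The number of $|\Bx|\le B$ for which $G_1(\Bx)$ and $G_2(\Bx)$ have a common prime factor $p>M$ is $O_{G_1,G_2}(B^n/M+B^{n-1})$.
\end{lemma}

The second is the Bombieri--Pila bound for lopsided boxes \cite[Theorem 15]{HB1}.

\begin{lemma}\label{BP}
Let $G\in\bZ[x,y]$ be irreducible over $\bQ$ and of bounded degree. Suppose that its coefficients and $X_1,X_2\ge2$ are at most $B^{O(1)}$. Let $T$ be the maximum of $X_1^iX_2^j$ over the monomials $x^iy^j$ of $G$. Then $G$ has
\[\ll B^\ep\exp\Big(\frac{\log X_1\log X_2}{\log T}\Big)\]
integer zeros with $|x|\le X_1$ and $|y|\le X_2$.
\end{lemma}

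Take any $\xi_1\asymp B^{1/(4k)}$. Let $\cN_1$ be the set of $|\Bx|\le B$ such that $p^k\nmid F(\Bx)$ for all $p\le\xi_1$, and put $N_1(B)=\#\cN_1$.

\begin{lemma}\label{N1}
We have $N_1(B)=C_{F,k}(2B)^n+O(B^{n-\delta})$. The number of tuples of primes in $\cN_1$ is given by \eqref{primes}.
\end{lemma}

\begin{proof}
We compare the indicator function of $\cN_1$ with
\[\sum_{b\le\xi_1,\ b^k\mid F(\Bx)}\mu(b).\]
The zeros of $F$ contribute $O(B^{n-1}\xi_1)$ to the total difference. At any other point the difference is $O(B^\ep)$. It vanishes unless the product of the primes $p\le\xi_1$ with $p^k\mid F(\Bx)$ exceeds $\xi_1$. In that case $b^k\mid F(\Bx)$ for some square-free $b\in(\xi_1,\xi_1^2]$. As $b^k\ll B^{1/2}$, \eqref{rho} shows that this happens at $O(B^{n+\ep}/\xi_1)$ points. So the total difference is $O(B^{n-\delta})$.

The first assertion now follows on counting in residue classes modulo $b^k$. For the second, we use the Siegel--Walfisz theorem for $b\le(\log B)^{2A}$. For larger $b$ we drop the primality condition and use \eqref{rho}.
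\end{proof}

Put $E_F(B)=N_1(B)-N_{F,k}(B)$. It remains to show that $E_F(B)=o(B^n)$ in Theorem \ref{MT}, and that $E_F(B)\ll B^{n-\delta}$ in Theorem \ref{MT2}. By Lemma \ref{Eke},
\[E_F(B)\le\sum_GE_G(B)+O(B^{n-\delta}),\]
where $G$ runs over the primitive irreducible factors of $F$. We therefore assume that $F$ is irreducible of degree $d$. We may also make a fixed unimodular change of variables, at the cost of multiplying $B$ by a constant. There are three types of $F$:
\begin{itemize}
\item[(I)] $F$ is a polynomial in a single rational linear form;
\item[(II)] $F$ is a product of linear polynomials over $\Qb$, but is not of type I;
\item[(III)] $F$ has no linear factor over $\Qb$.
\end{itemize}
Type I is left to \S\ref{one}. Put $H=\partial F/\partial x_1$ for type II and $H=H_F$ for type III.

\begin{lemma}\label{coords}
Let $F$ be of type II or III. After a unimodular change of variables, $F$ contains the monomial $x_1^d$ and is coprime to $H$. For type II, moreover, $F$ is a rational multiple of the norm of $\omega_0+\omega_1x_1+\dots+\omega_nx_n$, where the $\omega_i$ are integers in a number field of degree $d$ and $\omega_1,\omega_2$ are linearly independent over $\bQ$.
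\end{lemma}

\begin{proof}
Since $\mathrm{SL}_n(\bZ)$ is Zariski dense in $\mathrm{SL}_n$, we may impose finitely many non-empty open conditions on the change of variables. The presence of $x_1^d$ is one such condition.

For type II the linear factors are conjugate, and two of them have non-proportional homogeneous parts. We require that these remain non-proportional on the $(x_1,x_2)$-plane.

For type III the hypersurface $F=0$ has a smooth point with a tangent vector on which the Hessian form is non-zero. If the first axis has this direction and the second is transversal, then $H\ne0$ at that point. We require that $H$ be non-zero there, so that $F\nmid H$.
\end{proof}

When $x_3,\dots,x_n\in[-B,B]$ are fixed, we write $f(x,y)$ and $h(x,y)$ for the resulting specializations of $F$ and $H$. All estimates will be uniform in $x_3,\dots,x_n$. For any line on which $f$ is not identically zero,
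\begin{equation}\label{flex}
\text{$h$ vanishes wherever $f$ has a zero of order at least $3$ on the line.}
\end{equation}
For type II this holds because two linear factors vanish at such a point. For type III it holds because $H_f$ is the Hessian form evaluated at the tangent vector $(f_2,-f_1)$. For the same reason, $H_f$ vanishes on any line contained in $f=0$, in any characteristic.

Let $\xi_2>\xi_1$ be a parameter. Put
\begin{align*}
N_2(B)=\#\{|\Bx|\le B:{}&p^2\mid F(\Bx),\ p\nmid H(\Bx)\text{ for some }\xi_1<p\le\xi_2\},\\
N_3(B)=\#\{|\Bx|\le B:{}&p^k\nmid F(\Bx)\text{ for all }p\le\xi_2,\text{ and}\\
&q^k\mid F(\Bx),\ q\nmid H(\Bx)\text{ for some prime }q>\xi_2\}.
\end{align*}
For types II and III, Lemma \ref{Eke} gives
\begin{equation}\label{split}
E_F(B)\le N_2(B)+N_3(B)+O(B^{n-\delta}).
\end{equation}

\section{Curves modulo $p^2$ and the estimation of $N_2(B)$}\label{mid}

We first prove Theorem \ref{curve}; until that is done, implied constants depend only on $d$. We may assume that $p$ is large, that $B$ is an integer, and that the square is $[0,B)^2$. Put $K=\overline{\bF}_p$.

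The points to be counted reduce to distinct smooth points of $f=0$ modulo $p$. Each lies on exactly one irreducible component over $K$. That component is defined over $\bF_p$ and is not a line. Fix such a component $C$, with equation $g=0$, and let $S$ be the set of our points which reduce to it. We must show that $\#S\ll B^{2/3}$.

Write $c=(c_1,c_2)$ for the coordinates on $C$. Powers of pairs are taken coordinatewise. The formula $\partial c=(f_2(c),-f_1(c))$ defines a derivation of $\bZ[c]$ which kills $f$ and induces a non-zero derivation of $K[C]$. For $z\in\bZ^2$ define the Fermat quotient
\[U_z(c)=\frac{f\big((z+c)^p-z\big)-f(c)^p}{p}\in\bZ[c].\]
It has degree $O(p)$, and
\begin{equation}\label{dU}
\partial U_z\equiv\sum_{i=1}^2f_i(c^p)(z_i+c_i)^{p-1}\partial c_i\pmod p.
\end{equation}
For $v\in\bZ$ put $E_v(T)=((v+T)^p-v-T^p)/p\in\bZ[T]$. The next lemma is the only place where the congruence modulo $p^2$ is used.

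\begin{lemma}\label{local}
Let $s\in S$, $v=z+s$ and $t=c-s$. Then
\[U_z\equiv f_1(s)E_{v_1}(t_1)+f_2(s)E_{v_2}(t_2)\]
modulo $p$ and terms of degree at least $p$ in $t$.
\end{lemma}

\begin{proof}
Work modulo $p^2$ and terms of degree at least $p$ in $t$. Then
\[(z_i+c_i)^p-z_i\equiv s_i+pE_{v_i}(t_i).\]
Since $p^2\mid f(s)$, we obtain $f((z+c)^p-z)\equiv p\sum_if_i(s)E_{v_i}(t_i)$. Also $f(c)^p\equiv(f(c)-f(s))^p\equiv0$. Now divide by $p$.
\end{proof}

Let $c'$ be the coordinates on a second copy of $C$, and put
\[A=K[C\times C][w_1,w_2]\big/\big(w_i^p-w_i-c_i'+c_i:\ i=1,2\big).\]
This is a free $K[C\times C]$-module with basis $w_1^iw_2^j$, where $0\le i,j<p$. As $C$ is not a line, every non-zero linear form in $c$ has a pole on the normalization of $C$ of order between $1$ and $d<p$. So no non-zero $\bF_p$-linear combination of the $c_i'-c_i$ has the shape $\phi^p-\phi$, even after extending constants to the algebraic closure $\Omega$ of $K(c')$. By Artin--Schreier theory $A$ is a domain. If $\cK$ is its field of fractions, then $\cK\otimes_{K(c')}\Omega$ is a separable field extension of $\Omega(C)$.

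Extend $\partial$ to the polynomial ring $A[u]$ by
\[\partial c'=0,\qquad\partial w=\partial c,\qquad\partial u=\sum_{i=1}^2f_i(c')w_i^{p-1}\partial c_i.\]
For $z\in\bZ^2$, the substitutions $c'=c^p$, $w=z+c$, $u=U_z$ define a homomorphism of $K$-algebras $\pi_z\colon A[u]\to K[C]$. It commutes with $\partial$, by \eqref{dU}.

\begin{lemma}\label{trans}
No monic $P\in\cK[u]$ with $0<\deg P<p$ divides $\partial P$.
\end{lemma}

\begin{proof}
Since $\deg\partial P<\deg P$, we would have $\partial P=0$. The coefficient of $u^{\deg P-1}$ then shows that $\partial u=\partial\phi$ for some $\phi\in\cK$. Hence
\[\sum_if_i(c')w_i^{p-1}\,dw_i=d\phi\]
in the function field $\cK\otimes_{K(c')}\Omega$ of one variable over $\Omega$. The Cartier operator kills exact differentials and sends $\lambda w_i^{p-1}dw_i$ to $\lambda^{1/p}dw_i$ for $\lambda\in\Omega$. As $dw_i=dc_i$, the linear form $\sum_if_i(c')^{1/p}c_i$ has zero differential. But it is a non-constant function of degree less than $p$ on $C$ over $\Omega$, a contradiction.
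\end{proof}

For integers $1\le L\le M<p$, let $V\subset A[u]$ be the span over $K$ of the monomials
\[w_1^{i_1}w_2^{i_2}c_1^{i_3}(c_1')^{i_4}u^{i_5}\qquad(i_1,i_2<p,\quad i_3<M,\quad i_4,i_5<L).\]
These are linearly independent, so $\dim V=p^2L^2M$. We have the following zero estimate.

\begin{lemma}\label{zero}
If $Q\in V$ is non-zero, then $\pi_z(Q)=0$ for $O(pLM)$ values of $z\in[0,p)^2$.
\end{lemma}

\begin{proof}
Let $Q$ have degree $e$ in $u$ and leading coefficient $Q_e\in A$. We first find a non-zero $R\in A$ such that $\pi_z(Q)=0$ implies $\pi_z(R)=0$. If $e=0$ we take $R=Q$.

Let $e\ge1$. For $D=\partial$ or $D=\partial/\partial u$, consider the Sylvester map
\[(P_1,P_2)\mapsto P_1Q+P_2\,DQ\]
on pairs of polynomials in $\cK[u]$ of degree less than $e$. Its rank is $2e-\deg\gcd(Q,DQ)$. Since $e<p$, this equals
\begin{equation}\label{rank}
e+\sum_{P\mid Q,\ P\nmid DP}\deg P,
\end{equation}
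where $P$ runs over distinct monic irreducible polynomials. By Lemma \ref{trans} and separability, every factor of $Q$ contributes, for both choices of $D$. So the two ranks have a common value $r$. Let $R$ be $Q_e$ times a non-zero $r\times r$ minor of the Sylvester matrix for $\partial$.

Suppose that $\pi_z(Q)=0$ and $\pi_z(Q_e)\ne0$. Apply $\pi_z$ to the coefficients of $Q$, keeping $u$ as a variable with $\partial u=\partial U_z$. Formula \eqref{rank} holds for the resulting polynomial in $K(C)[u]$. This polynomial has the factor $u-U_z$, which is killed by $\partial$. So its rank for $\partial$ is less than its rank for $\partial/\partial u$. The latter is at most $r$, since specialization cannot increase rank. Thus $\pi_z(R)=0$, as required.

Now eliminate $c'=w^p-w+c$. Then $A$ is the coordinate ring of the irreducible surface
\[\Sigma=\{(w,c)\in\bA^4:g(c)=g(w^p-w+c)=0\}.\]
The coefficients of $Q$ and $\partial Q$ have degree $O(pL)$ in $w$ and $O(M)$ in $c$. So $R$ has degree $O(pL^2)$ in $w$ and $O(LM)$ in $c$. If $\pi_z(R)=0$, then $R$ vanishes on the curve $\{(z+c,c):c\in C\}\subset\Sigma$, and these curves are pairwise disjoint.

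For all but finitely many $\xi\in K$, the hyperplane $w_1=\xi$ meets each of these curves, and meets $\Sigma\cap\{R=0\}$ in a finite set. This set is cut out by three equations in $(w_2;c)$, of bidegrees
\[(0,O(1)),\qquad(O(p),O(1)),\qquad(O(pL^2),O(LM)).\]
By B\'ezout's theorem in $\bP^1\times\bP^2$ it has $O(pLM+pL^2)=O(pLM)$ points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curve}]
Take $L=\lceil B^{4/3}/p\rceil$ and $M=\lfloor\gamma B^{2/3}\rfloor$, where $\gamma>0$ is small in terms of $d$. Then $B^{4/3}\le pL\le2B^{4/3}$, and $L\le M<p$ for large $p$.

Given $Q\in V$ and an integer point $v\in[0,2B)^2$, substitute
\[w=v+t,\qquad c=c'+t,\qquad u=f_1(c')E_{v_1}(t_1)+f_2(c')E_{v_2}(t_2)\]
in the monomials of $Q$, and delete all terms of degree at least $M$ in $t$. The result is a polynomial $Q_v(c',t)$ of total degree $O(M)$, depending linearly on $Q$. We require that $Q_v(c',c-c')$ vanish on $C\times C$ for every $v$. This imposes $O(B^2M^2)$ linear conditions, while $\dim V\ge B^{8/3}M$. So there is a solution $Q\ne0$ if $\gamma$ is small.

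Since $pLM\le2\gamma B^2$, Lemma \ref{zero} provides $z\in[0,B)^2$ with $\pi_z(Q)\ne0$. Let $s\in S$. On $C$ we have $c^p=s+(c-s)^p$. Together with Lemma \ref{local}, this shows that $\pi_z(Q)-Q_{z+s}(s,c-s)$ vanishes to order at least $M$ at $s$. The second term is zero on $C$. So $\pi_z(Q)$ has a zero of order at least $M$ at every point of $S$. It is given by a polynomial of degree $O(pL)$, whence $\#S\ll pL/M\ll B^{2/3}$.
\end{proof}

\subsection{Estimating $N_2(B)$}
Suppose that $F$ is of type III. Subdividing or enlarging the square in Theorem \ref{curve}, we see that for every prime $p$ there are
\[\ll B^2p^{-4/3}+B^{2/3}+p^{1/2}\]
points $|x|,|y|\le B$ with $p^2\mid f$ and $p\nmid h$. Therefore
\begin{equation}\label{N2III}
N_2(B)\ll B^n\xi_1^{-1/3}+B^{n-2}\big(B^{2/3}+\xi_2^{1/2}\big)\pi(\xi_2).
\end{equation}

For type II we use lattices, following Greaves \cite{Gre} and Hooley \cite{Hoo3}.

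\begin{lemma}\label{lattice}
Let $F$ be of type II, and let $\cP$ be a set of $P$ primes exceeding $\xi_1$. The number of $|x|,|y|\le B$ with $p^2\mid f$ and $p\nmid h$ for some $p\in\cP$ is $O(P+BP^{1/2}+B^2/\xi_1)$.
\end{lemma}

\begin{proof}
Since $p\nmid h$, a prime above $p$ in the splitting field divides only one of the linear factors of $F(\Bx)$. As $p$ is large, it is unramified. Hence $\omega_0+\sum\omega_ix_i\in\fp^2$ for some prime ideal $\fp\mid p$. Thus $(x,y)$ lies in a fixed coset of the lattice
\[\{v\in\bZ^2:\omega_1v_1+\omega_2v_2\in\fp^2\},\]
whose index is at least $p^2$. If $\lambda_\fp$ is its first minimum, the coset has $O(1+B/\lambda_\fp+B^2/p^2)$ points in the square.

A non-zero vector $|v|\le B$ lies in $O(1)$ of these lattices, because the norm of $\omega_1v_1+\omega_2v_2$ is non-zero and $O(B^d)$. So $O(\lambda^2)$ of the lattices have $\lambda_\fp\le\lambda$, for any $\lambda\le B$. This gives $\sum_\fp B/\lambda_\fp\ll P+BP^{1/2}$, and the lemma follows.
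\end{proof}

\section{Estimating $N_3(B)$ when $k>7d/12$}\label{large}

Let $F$ be of type II or III, and let $k>7d/12$. Take $\xi_2=B^{4/3-\sigma}$ for a small fixed $\sigma>0$. Then $N_2(B)\ll B^{n-\delta}$, by \eqref{N2III} and Lemma \ref{lattice}. In this section we prove that
\begin{equation}\label{N3bd}
N_3(B)\ll B^{n-\delta}.
\end{equation}

We discard the $O(B^{n-1})$ points at which the discriminant of $F$ with respect to $x_1$ vanishes. If $d/k<4/3$ there is nothing to count. If $(d,k)=(3,2)$, then $F(\Bx)=aq^2$ with $0<|a|\ll B^{1/3+2\sigma}$. For fixed $a,x_2,\dots,x_n$, Lemma \ref{BP} gives $O(B^{1/2+\ep})$ solutions, and \eqref{N3bd} follows. So we may assume that $k\ge3$.

Fix $x_3,\dots,x_n$; we may suppose that $f$ is separable over $\bQ(y)$. It suffices to consider the primes $B^\eta<q\le B^{\eta+\sigma}$ for finitely many fixed $\eta\in[4/3-\sigma,d/k]$. Let $S$ be the set of integer triples $(x,y,q)$, with $q$ such a prime, for which
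\[|x|,|y|\le B,\qquad f(x,y)\ne0,\qquad q^k\mid f(x,y),\qquad q\nmid h(x,y).\]
For type II we keep only one triple for each prime $q$ that occurs. In view of Lemma \ref{lattice}, it is enough for both types to show that $\#S\ll B^{2-\delta}$.

The rational function $a=f/q^k$ takes integer values on $S$. Give the functions $x$, $y$ and $x+y$ weight $1$, give $q$ weight $\beta=\eta+\sigma$, and give $a$ weight $\alpha=d-k\eta+\sigma$. A function of weight $\omega$ is then $O(B^\omega)$ on $S$. The expression $\eta(1-k\eta/d)$ decreases for $\eta\ge1$ and is less than $8/27$ at $\eta=4/3$. So for small $\sigma$ there is a number $m$ with
\begin{equation}\label{params}
\frac58<m<\frac23,\qquad\frac{\alpha\beta}{d}<m^3,\qquad\alpha<\frac{2d}9.
\end{equation}

Let $Z\subseteq\bA^3$ be an irreducible variety over $\Qb$, of dimension $j\ge1$ and degree at most $\Delta$. Until the end of Lemma \ref{cut}, constants may depend on $\Delta$. Call $Z$ \emph{full} if every polynomial of degree at most $\Delta$ vanishing on $S\cap Z$ vanishes on $Z$. In particular a full variety meets $S$, so none of $q,f,h$ vanishes identically on it.

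\begin{lemma}\label{volume}
Let $Z$ be full. Then either $\#(S\cap Z)\ll1$, or there is a transcendence basis $g_1,\dots,g_j\in\{x,y,x+y,q,a\}$ of $\Qb(Z)$, with weights $\omega_1,\dots,\omega_j$, such that
\[V:=\frac{[\Qb(Z):\Qb(g_1,\dots,g_j)]}{\omega_1\cdots\omega_j}>m^{-j}.\]
\end{lemma}

\begin{proof}
If $j=3$, the basis $y,q,a$ gives $V=d/(\alpha\beta)$, which suffices by \eqref{params}.

Let $j=2$. It is enough to obtain $V\ge21/8$. Let $e$ be the degree in $q$ of the equation of $Z$. If $e\ge3$ we use $x,y$. If $e=0$ we use $a$ and one of $x,y$, and get $V\ge k/\alpha>21/8$.

If $e=1$ or $2$, regard $\Qb(Z)$ as a function field of one variable over $\Qb(y)$. The zero divisor of $f$ has degree $de$, and each zero has order at most $e$. Let $r$ be the degree of the reduced zero divisor of $q$. Then the polar divisor of $a$ has degree at least $(k-e)r$, and its zero divisor has degree at least $e(d-r)$. Taking a weighted mean, we find that
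\[[\Qb(Z):\Qb(y,a)]\ge\frac{de(k-e)}k\ge\frac{2d}3.\]
So the basis $y,a$ gives $V>3$.

Let $j=1$. If $x$ and $y$ are constant on $Z$, there are $O(1)$ choices for $q$. If one of $x,y,x+y$ has degree at least $2$ on $Z$, then $V\ge2$. Otherwise $Z$ projects birationally onto a line in the $(x,y)$-plane. Let $\tau\in\{x,y\}$ be a parameter on this line. Then $x,y,q$ are rational functions of $\tau$. As $Z$ is full, their coefficients can be found by solving linear equations at the points of $S\cap Z$. So they may be taken to be integers of size $B^{O(1)}$.

Suppose that $q$ is constant on $Z$. For type II there is then at most one point. For type III, the line is not contained in $f=0$ modulo $q$, since $q\nmid h$. As $q>2B$, there are at most $d$ points.

Suppose that $q$ is not constant. Write each of $q,f,h\in\bQ(\tau)$ as a constant times a product of powers of pairwise coprime primitive irreducible polynomials $\psi_i\in\bZ[\tau]$. The constants and the pairwise resultants of the $\psi_i$ have height $B^{O(1)}$. So they involve $O(1)$ primes exceeding $B$, and each of these is the value of $q$ at $O(1)$ points. At any other point of $S\cap Z$, the prime $q$ divides exactly one $\psi_i(\tau)$, and does so to the first power. Then $q^k\mid f$ forces $\psi_i^k$ to divide $f$ as a polynomial in $\tau$. By \eqref{flex}, $\psi_i$ divides $h$. Hence $q\mid h$, contrary to the definition of $S$.
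\end{proof}

The next two lemmas amount to a special case of the affine counting theorem of \cite[\S3]{OAI}, which develops ideas of Heath-Brown \cite{HB1} and Salberger \cite{Sal}. This case has a short proof, which we include.

\begin{lemma}\label{cut}
For any $Z$ as above, full or not, there are positive integers $J(Z,s)\le B^{O(1)}$, for $s\in S\cap Z$, with the following property. Let $Q\in[B^m,B]$ be square-free and let $r\in(\bZ/Q\bZ)^3$. Then some polynomial $P_{Z,Q,r}$ of degree $O(1)$, not identically zero on $Z$, vanishes at every $s\in S\cap Z$ with $s\equiv r\pmod Q$ and $(J(Z,s),Q)=1$.
\end{lemma}

\begin{proof}
This is clear if $Z$ is not full or if $\#(S\cap Z)\ll1$. Otherwise the polynomials of degree at most $\Delta$ vanishing on $Z$ have a basis with integer coefficients of size $B^{O(1)}$, by Cramer's rule. Their Jacobian matrix has generic rank $3-j$ on $Z$, as one sees from the equations of the projections of $Z$ to coordinate subspaces of dimension $j+1$. Choose $3-j$ members of the basis with a Jacobian minor $G$ not identically zero on $Z$; if $j=3$ take $G=1$. Put $J(Z,s)=\max(1,|G(s)|)$. We shall make $G$ a factor of $P_{Z,Q,r}$, so we may assume that $G(r)$ is a unit modulo $Q$.

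Take $g_1,\dots,g_j$ from Lemma \ref{volume}. The extension $\Qb(Z)/\Qb(g_1,\dots,g_j)$ has bounded degree, and has a basis of monomials in $x,y,q$ of bounded degree. Multiply these by all monomials in the $g_i$ of weight at most $W$. We obtain $N\sim VW^j/j!$ functions which are linearly independent on $Z$ and integral on $S$. Evaluate them at $N$ points of $S\cap Z$ in the class $r$. The determinant is an integer of size $O_W(B^\Theta)$, where $\Theta\sim\frac j{j+1}WN$ as $W\to\infty$.

Let $\ell\mid Q$ be prime. Both $G$ and $q$ are $\ell$-adic units at our points. By the implicit function theorem, all the functions are given there by power series over $\bZ_\ell$ in $j$ local parameters, which take values in $\ell\bZ_\ell$. Expanding the determinant, we see that it is divisible by $\ell^\nu$, where $\nu$ is the sum of the degrees of the first $N$ monomials in $j$ variables. Thus it is divisible by $Q^\nu$, and
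\[\nu\sim\frac j{j+1}(j!N)^{1/j}N\sim V^{1/j}\Theta.\]
Since $mV^{1/j}>1$, the determinant vanishes for a suitable $W=O(1)$ and large $B$. So a non-trivial linear combination of the functions vanishes on the whole class. Multiply it by $G$ and by a power of $q$ to obtain $P_{Z,Q,r}$.
\end{proof}

\begin{lemma}\label{count}
We have $\#S\ll B^{3m+\ep}$.
\end{lemma}

\begin{proof}
Fix a large integer $t$. Let $\cP$ be the set of primes in $(B^{m/t},2B^{m/t}]$, and let $\cQ_i$ be the set of products of $t+i$ distinct members of $\cP$. For $0\le i\le3$, $Q\in\cQ_i$ and $r\in(\bZ/Q\bZ)^3$, we construct algebraic sets $Y_i(Q,r)$ of dimension at most $3-i$ and bounded total degree. They will have the property that each $s\in S$ lies in $Y_i(Q,s)$ for all but a proportion $O(1/\#\cP)$ of the $Q\in\cQ_i$.

Start with $Y_0=\bA^3$. For $Q\in\cQ_{i+1}$, form the intersection of the sets $Y_i(Q/\ell,r)$ over the primes $\ell\mid Q$. Replace each of its components $Z$ of dimension $3-i$ by $Z\cap\{P_{Z,Q,r}=0\}$, and call the result $Y_{i+1}(Q,r)$.

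Any such $Z$ is a component of every $Y_i(Q/\ell,r)$. So if $s\notin Y_{i+1}(Q,s)$, there is a prime $\ell\mid Q$ such that either $s\notin Y_i(Q/\ell,s)$, or $\ell\mid J(Z,s)$ for a component $Z$ of $Y_i(Q/\ell,s)$ through $s$. The first alternative holds for a proportion $O(1/\#\cP)$ of the $Q$, by induction. So does the second, because $s$ and $Q/\ell$ leave only $O(1)$ possibilities for $\ell$. This completes the construction.

By averaging, there is a $Q\in\cQ_3$ for which the finite sets $Y_3(Q,r)$ cover at least half of $S$. Hence $\#S\ll Q^3\ll B^{3m(1+3/t)}$.
\end{proof}

Since $m<2/3$, this proves \eqref{N3bd}.

\section{Estimating $N_3(B)$ for quartics}\label{quartic}

Let $(d,k)=(4,2)$. For type II, take $\xi_2$ to be a large multiple of $B^2$. Then $N_3(B)=0$, and Lemma \ref{lattice} gives $N_2(B)\ll B^n(\log B)^{-1/2}$.

For type III, take $\xi_2=B^{4/3}(\log B)^{1/2}$. Then \eqref{N2III} gives $N_2(B)\ll B^n(\log B)^{-1/4}$. We show that $N_3(B)=o(B^n)$. Since we may replace $F$ by $-F$, it suffices to count the points with $F(\Bx)>0$. At these points
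\[F(\Bx)=aq^2,\qquad a\text{ square-free},\qquad1\le a\ll B^{4/3}/\log B.\]

Put $u=(\log\log B)^{1/4}$ and $z=B^{1/u}$. Write $a=a_1a_2$, where $a_1$ is the product of the primes $\ell\le z$ dividing $F(\Bx)$. Then $a_2$ has at most $2u$ prime factors. Each $\ell\le z$ divides $F(\Bx)$ at $O(B^n/\ell)$ points. So $\log a_1$ has mean $O(\log z)$ on the cube, and the number $\omega(a_1)$ of its prime factors has mean $O(\log\log B)$. By this and Lemma \ref{Eke}, we may discard $o(B^n)$ points and assume that
\begin{equation}\label{typical}
a_1\le B^{1/100},\qquad\omega(a_1)\le(\log\log B)^2,\qquad(a_2,H(\Bx))=1.
\end{equation}

Consider a dyadic range $A/2<a\le A$, and put $T=B^{4/3}/A\gg\log B$. Let $g(a_1)=\rho_F(a_1)/a_1^{n-1}$. As $F$ is irreducible, the Lang--Weil bound and the prime ideal theorem give $\sum_{\ell\le z}g(\ell)/\ell=\log\log z+O(1)$. Hence $\sum_{a_1}(1+g(a_1))/a_1\ll\log z$. Also, $O(1+Y/\log z)$ integers up to $Y$ are free of primes up to $z$. Summing over the $a$ allowed by \eqref{typical}, we get
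\begin{equation}\label{asum}
\sum_{a\le A}(1+g(a_1))\ll A+\min(A,B^{1/100})\log B\ll A\log T.
\end{equation}

Fix $a$, and put $s=\lfloor\sqrt{\log T}\rfloor$. By the Lang--Weil bound there is an $\ell_0$, depending only on $F$, with the following property: for primes $\ell>\ell_0$ not dividing $a$, the value $aF(\Bx)$ is a square modulo $\ell$ for at most $2/3$ of all $\Bx\in\bF_\ell^n$. Let $\cD$ be the product of the first $s$ such primes. By \eqref{typical} they are $O((\log T)^3)$, so $\cD\ll T^{1/100}$. Put $M=a_1\cD\le B$.

Fix also $x_3,\dots,x_n$. Let $\psi$ be the indicator function of the $(x,y)$ modulo $M$ for which $a_1\mid f$ and $af$ is a square modulo $\cD$. Let $\Psi$ be its mean. Let $\chi$ be the indicator function of the $(x,y)$ modulo $a_2$ for which $f$ is zero and $h$ is a unit. Our points satisfy $\psi\chi=1$.

Modulo a prime $\ell\mid a_2$, no component of $f=0$ meeting $h\ne0$ is a line. So Bombieri's bound \cite[Theorem 6]{Bom} shows that the sum of a non-trivial additive character of $\bF_\ell^2$ over $\{f=0,\ h\ne0\}$ is $O(\ell^{1/2})$. With Fourier coefficients normalized as means, it follows that
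\[|\widehat\chi(\Br)|\le e^{O(u)}a_2^{-3/2}\gcd(r_1,r_2,a_2)^{1/2}.\]

Choose a Schwartz function $W\ge0$ on $\bR^2$, with $W\ge1$ on $[-1,1]^2$ and $\widehat W$ supported in $[-1,1]^2$. Put $R=Ma_2/B$. By Poisson summation and the Chinese remainder theorem,
\[\sum_{x,y}W\Big(\frac xB,\frac yB\Big)\psi(x,y)\chi(x,y)\ll B^2\sum_{|\Br|\le R}\big|\widehat\psi(\overline{a_2}\,\Br)\,\widehat\chi(\overline M\,\Br)\big|,\]
where the bars denote inverses modulo $M$ and $a_2$ respectively. For $\Br\ne0$ we use Cauchy's inequality and the estimates
\[\sum_{|\Br|\le R}|\widehat\psi(\overline{a_2}\,\Br)|^2\ll\Big(1+\frac{a_2}B\Big)^2\Psi,\qquad\sum_{0<|\Br|\le R}\gcd(r_1,r_2,a_2)\le e^{O(u)}R^2,\]
the first of which follows from Parseval's identity. The number of pairs $(x,y)$ is therefore at most
\[e^{O(u)}\Big(\frac{B^2\Psi}{a_2}+M\Psi^{1/2}\big(a_2^{1/2}+Ba_2^{-1/2}\big)\Big).\]

The average of $\Psi$ over $x_3,\dots,x_n$ is $O((2/3)^sg(a_1)/a_1)$. So $a$ accounts for at most
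\[e^{O(u)}B^{n-2}(1+g(a_1))\Big((2/3)^s\frac{B^2}a+\cD a^{1/2}+\cD a_1Ba^{-1/2}\Big)\]
points $\Bx$. By \eqref{asum}, the dyadic range contributes at most
\[e^{O(u)}B^n(\log T)\Big((2/3)^{\sqrt{\log T}}+T^{-1}+B^{-1/4}\Big).\]
Finally we sum over the dyadic values $\log B\ll T\le B^{4/3}$. The total is
\[\ll B^n\exp\big(O(u)-\delta\sqrt{\log\log B}\big)=o(B^n).\]

\section{Polynomials in one linear form: completing the proofs}\label{one}

By \eqref{split} and the last two sections, the required bounds for $E_F(B)$ hold for types II and III. For type I we may take $n=1$ and $F=f(x)$, irreducible of degree $d$.

Suppose that $(d,k)=(4,2)$ or $(5,3)$. Theorem 1.1 of \cite{OAI} states that an irreducible $f\in\bZ[x]$ of degree $4\le d\le8$ with no fixed prime $k$-th power divisor, where $k=d-2$, is $k$-free at $C_{f,k}B+o(B)$ integers in $[1,B]$. Applying it to $f(x)$ and $f(-x)$ and comparing with Lemma \ref{N1}, we get $E_f(B)=o(B)$. These two cases do not arise in Theorem \ref{MT2}. In all other cases we use the following lemma.

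\begin{lemma}\label{onevar}
Let $k>7d/12$, $k\ge2$ and $(d,k)\ne(5,3)$. For small $\sigma>0$, there are $O(X^{1-\delta})$ integers $X<x\le2X$ such that $q^k\mid f(x)$ for some prime $q>X^{1-\sigma}$.
\end{lemma}

\begin{proof}
Write $f(x)=aq^k$. If $k\ge d$ then $0<|a|\ll X^{d\sigma}$, and Lemma \ref{BP} gives $O(X^{1/2+\ep})$ solutions for each $a$. So assume that $\kappa=k/d<1$, and restrict to a dyadic range $q\asymp X^\eta$, where $1-\sigma\le\eta\le1/\kappa$. Put
\[m_0(\eta)=\frac{\big(3(1-\kappa)-(2\kappa-1)(\eta-1)\big)^2}{4(1-\kappa)},\qquad m=m_0(\eta)+\sigma.\]
On $[1,1/\kappa]$ we have $m_0'\le-(2\kappa-1)\le-1/d$. Also
\[m_0(1/\kappa)=\frac{(1-\kappa)(1+\kappa)^2}{4\kappa^2}>\frac1\kappa-1.\]
Hence $R=X^{(1+m-\eta)/2}$ exceeds $1$. We sort the solutions into sectors $\theta\le q/x<\theta+R^{-2}$, where $\theta\asymp X^{\eta-1}$ runs over multiples of $R^{-2}$. In a sector, $w=X^{1-\eta}q/x$ lies within $X^{-m}$ of some $w_0\asymp1$.

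Consider the monomials $x^eq^ja^i$ with $0\le e<d$ and $e+j+(d-k)i\le W$, where $W$ is a large integer. They are linearly independent as functions of $x$ and $q$, and their number is $N\sim W^2/(2(1-\kappa))$. Each has the shape
\[X^{(\eta-1)(j-ki)}\,x^W\,\Phi(1/x)\,w^{j-ki},\]
where $\Phi$ is a polynomial independent of $X$. The mean of $j-ki$ is asymptotic to $-(2\kappa-1)W/(3(1-\kappa))$.

Form the determinant of their values at $N$ solutions in one sector. Remove the first two factors above, and expand the rest in powers of $1/x$ and $w-w_0$. A non-zero term in the expansion of the determinant involves $N$ distinct monomials $x^{-b}(w-w_0)^l$, each of size $O(X^{-b-ml})$. The $N$ smallest values of $b+ml$ have mean asymptotic to $\frac23\sqrt{2mN}$. So the determinant is $O_W(X^{\Theta WN})$, where
\[\Theta=1-\frac{(2\kappa-1)(\eta-1)}{3(1-\kappa)}-\frac23\sqrt{\frac m{1-\kappa}}+o(1)\qquad(W\to\infty).\]
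By the choice of $m$, this is negative for large $W$, uniformly in $\eta$. The determinant is an integer, so it vanishes. After clearing powers of $q$, we find that the solutions in the sector lie on $O(1)$ curves $G(x,q)=0$. Here $G\ne\pm q$ is irreducible, of bounded degree, and has integer coefficients of size $X^{O(1)}$.

If $\deg G<d$, then $q$ divides the resultant of $G(x,0)$ and $f(x)$, which is non-zero. This leaves $O(1)$ primes $q$, each with $O(1)$ values of $x$.

Suppose that $\deg G\ge d$. Choose coprime $r,s$ with $1\le r\le R$ and $|r\theta-s|\le1/R$. Choose $r',s'$ with $rs'-r's=1$ and $0\le r'<r$. The new coordinates $y_1=rq-sx$ and $y_2=r'q-s'x$ satisfy $y_1\ll X/R$ and $y_2=(r'y_1-x)/r\ll X/r$. By Lemma \ref{BP}, the sector contains $O(X^\ep(X/r)^{1/d})$ solutions.

For each $r$ there are $O(rX^{\eta-1+\sigma})$ values of $s$, and each pair $(r,s)$ serves $O(R/r)$ sectors. The total is therefore
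\[\ll X^{\eta-1+\sigma+\ep}R\sum_{r\le R}(X/r)^{1/d}\ll X^{m+(1+\eta-m)/(2d)+\sigma+\ep}.\]
Since $m_0'\le-1/d$, the function $m_0+(1+\eta-m_0)/(2d)$ decreases on $[1,1/\kappa]$. At $\eta=1$ it is less than $1$ exactly when
\[\frac94(1-\kappa)<\frac{2d-2}{2d-1}.\]
The left side is less than $15/16$, so this holds for $d\ge9$. For $d\le8$ it suffices to check the pairs $(d,k)=(3,2)$, $(4,3)$, $(5,4)$, $(6,4)$, $(7,5)$ and $(8,5)$, and it holds for each. The lemma follows on taking $\sigma$ small.
\end{proof}

The primes $\xi_1<p\le X^{1-\sigma}$ give $p^k\mid f(x)$ for $O(X/\xi_1+X^{1-\sigma})$ integers $X<x\le2X$. We combine this with Lemma \ref{onevar}, for both $f(x)$ and $f(-x)$, and sum over dyadic $X\le B$. We obtain $E_f(B)\ll B^{1-\delta}$. This completes the proofs of Theorems \ref{MT} and \ref{MT2}.

\end{document}
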